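# Semidefinite lifts of 0/1 polytopes can be exponentially smaller than linear lifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit 0/1 polytopes $P_k$ that have exact semidefinite lifts of size $k^{O(1)}$, while every linear lift has size $2^{\Omega(k)}$. Equivalently, we separate positive semidefinite rank from nonnegative rank exponentially on slack matrices of polytopes. The best previous gap we know of was nearly quadratic. The lower bound also holds for approximations within a factor $k$, for second-order cone programs, and for semidefinite programs with blocks of order at most $k$.

## 1. Introduction

A *lift* of a convex set $Q$ over a closed convex cone $K$ is a representation $Q=\pi(K\cap\mathcal A)$, where $\mathcal A$ is an affine subspace and $\pi$ is an affine map. For a polytope $P$, let $\operatorname{xc}(P)$ be the least $s$ such that $P$ has a lift over $\mathbb R_+^s$. Define $\operatorname{sxc}(P)$ in the same way using real positive semidefinite $s\times s$ matrices. These numbers are the nonnegative rank and the psd rank of the slack matrix of $P$ [Yan, GPT].

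Always $\operatorname{sxc}(P)\le\operatorname{xc}(P)$. A basic question is whether semidefinite programs can describe polytopes much more compactly than linear programs. Fawzi, Gouveia, Parrilo, Robinson and Thomas [FGPRT, §9] ask for a family of polytopes with a large, for instance exponential, gap.

### Previous results

- **Polytopes.** The largest gap known to us is due to Fawzi, Saunderson and Parrilo [FSP]. Certain trigonometric cyclic polytopes have $\operatorname{sxc}=O(d\log d)$ and $\operatorname{xc}=\Omega(d^2)$. Stable set polytopes of perfect graphs have small semidefinite lifts, but they also have linear lifts of size $n^{O(\log n)}$ [Yan].
- **Matrices and relaxations.** Exponential gaps are known for general nonnegative matrices [FMPTW], for approximating nonpolyhedral spectrahedra [BFPS, Faw], and for approximating Max-Cut [KMR]. These results do not supply a polytope with a small exact semidefinite lift.
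- **The standard hard polytopes.** The cut and travelling salesman polytopes [FMPTW] and the matching polytope [Rot] have no small linear lifts. They have no small semidefinite lifts either, by [LRS] and the recent preprint [OAI]. See also [KL].

### New results

We use $\pm1$ coordinates, which are affinely equivalent to 0/1 coordinates. All implied constants are absolute.

**Theorem 1.** For every sufficiently large $k$ there is a polytope $P=P_k\subseteq\mathbb R^N$, with $N=k^{O(1)}$, vertices in $\{-1,1\}^N$ and $0\in P$, such that the following hold.

(a) $\operatorname{sxc}(P)\le k^{O(1)}$, and such a lift can be constructed in deterministic time $k^{O(1)}$.

(b) $\operatorname{xc}(P)=2^{\Theta(k)}$.

(c) Suppose $P\subseteq Q\subseteq kP$ and $Q$ has a lift over $K_1\times\dots\times K_R$, where the $K_j$ are arbitrary closed convex cones of dimension at most $k^2$. Then $R\ge2^{\Omega(k)}$.

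Thus $\operatorname{xc}(P)\ge2^{\operatorname{sxc}(P)^{c}}$ for an absolute constant $c>0$. The constant is small and we do not optimize it.

Part (c) covers exponential cones, power cones and semidefinite blocks of order at most $k$. It also shows that second-order cone lifts have exponential total dimension, since a $d$-dimensional Lorentz cone has a lift over $O(d)$ three-dimensional ones.

The lower bound already holds for the Fawzi–Parrilo parameter [FP]
$$\tau_+(S)=\min\Big\{\sum_j\lambda_j:\ S=\sum_j\lambda_jS_j,\ \lambda_j\ge0,\ 0\le S_j\le S,\ \operatorname{rank}S_j\le1\Big\}.$$
Gribling, de Laat and Laurent [GdLL] show that $\tau_+$ is the limit $\xi_\infty^+$ of their commutative moment hierarchy. For the matching polytope, they ask whether a certificate that $\xi_\infty^+$ is large can be extended to a lower bound on psd rank. The next result shows that no such transfer holds for 0/1 polytopes in general.

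**Corollary 2.** The slack matrix $S$ of $P_k$ has psd rank $k^{O(1)}$, while $\xi_\infty^+(S)=\tau_+(S)\ge2^{\Omega(k)}$.

### Method

The polytope is the convex hull of an error-correcting code and two small Hamming balls. The balls ensure that a valid inequality can be nearly tight at only polynomially many codewords. A semidefinite relaxation can certify this list-decoding property, and the few exceptional codewords can then be handled exactly. On the other hand, a random codeword has nearly the same low moments as a list of products of two independent signs. This forces linear lifts to be large.

Several ingredients are known. We use Tanner codes on expanders [SS] and expander walks [AKS]. Deriving list decoding from a sum-of-squares proof of distance, applied to two independent pseudo-codewords, is an idea of Jeronimo, Srivastava and Tulsiani [JST]. Comparing two inputs gate by gate is in the spirit of Hrubeš [Hru]. The lower bound is inspired by Fawzi's use of hypercontractivity and Gaussian width [Faw]. The new ingredients are the design of the polytope and the passage from approximate decoding to an exact lift.

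## 2. The construction

Throughout, $k$ is sufficiently large. Let $\alpha$ be the largest power of two with $\alpha\le k^{-5}$, and put
$$\beta=\alpha^8,\qquad \Omega=\mathbb F_2^{2k}.$$
For real vectors, $\langle x,y\rangle$ is the *average* of the products $x_iy_i$, and $\|x\|^2=\langle x,x\rangle$. The unnormalized versions are written $x\cdot y$ and $|x|$.

### A family of hash functions

Fix a large constant $D$ for which we have the following two objects.

- An explicit simple $D$-regular graph on $n$ vertices, with $k\le n\le O(k)$, whose normalized adjacency matrix $W$ has norm at most $0.01$ on $\mathbf 1^\perp$. Nonbipartite Ramanujan graphs suffice [LPS].
- A linear code $C_0\subseteq\mathbb F_2^D$ of dimension at least $3D/4$ and distance at least $0.03D$. It exists by the Gilbert–Varshamov bound.

Order the edges at each vertex. Consider the labelings of the edges by bits such that the labels at every vertex form a word of $C_0$. They form a linear space of dimension at least $nD/2-nD/4\ge2k$.

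Choose $2k$ edges whose labels are linearly independent on this space. We can then encode $m\in\Omega$ linearly as a labeling in which these edges carry the bits $m_1,\dots,m_{2k}$. Let $c_u(m)\in C_0$ be the word seen at vertex $u$.

Let $\ell=O(\log k)$ be the least integer with
$$4k^2n\,(0.99)^\ell\le\beta. \tag{1}$$
For each ordered pair of $\ell$-step walks in the graph, define a hash function $h$ by concatenating the words $c_u(m)$ along both walks. Let $\mathcal H$ be this family, indexed by the pairs of walks.

Each $h$ is $\mathbb F_2$-linear and has $t=2(\ell+1)D$ output bits. We regard its values as elements of $\mathbb F_q$, where $q=2^t$. Both $q$ and $|\mathcal H|$ are $k^{O(1)}$. Also $q\ge\beta^{-2}$ by (1), and $t\le2k$.

### The code

The coordinates are the triples $e=(h,a,b)\in\mathcal H\times\mathbb F_q\times\mathbb F_q$. Thus $N=|\mathcal H|q^2$, and $\alpha N$ is an integer. Put
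$$\nu=\lceil\log_2N\rceil,\qquad r=2\lfloor k/(4\nu)\rfloor=\Theta(k/\log k).$$

Choose elements $\gamma_{h,a},\gamma'_{h,b}\in\mathbb F_{2^k}$ such that any $2r$ members of this combined family are linearly independent over $\mathbb F_2$. There are at most $N$ members. We may therefore take the Vandermonde vectors $(1,\omega,\dots,\omega^{2r-1})$ for distinct $\omega\in\mathbb F_{2^\nu}$, which have $2r\nu\le k$ bits.

View $m\in\Omega$ as a pair $(m^{(1)},m^{(2)})\in\mathbb F_{2^k}^2$, and write $\operatorname{Tr}$ for the trace from either finite field to $\mathbb F_2$. Define
$$X_{h,a}(m)=(-1)^{\operatorname{Tr}(\gamma_{h,a}m^{(1)}m^{(2)})},\qquad Y_{h,b}(m)=(-1)^{\operatorname{Tr}(\gamma'_{h,b}m^{(1)}m^{(2)})}.$$
The codeword $v(m)\in\{-1,1\}^N$ is
$$v_{h,a,b}(m)=X_{h,a}(m)\,Y_{h,b}(m)\,(-1)^{\operatorname{Tr}(ab\,h(m))}. \tag{2}$$

### The polytope

Let $A\subseteq\{-1,1\}^N$ be the set of vectors with at most $\alpha N$ entries equal to $-1$. Define
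$$P=\operatorname{conv}\big(v(\Omega)\cup A\cup(-A)\big).$$
Since $\alpha N$ is an integer,
$$\operatorname{conv}A=\{y\in[-1,1]^N:\ \langle\mathbf 1,y\rangle\ge1-2\alpha\}. \tag{3}$$

## 3. Sum-of-squares certificates

### Features and degree

Each $v_e$ has the form $(-1)^p$, where $p$ is a multilinear polynomial over $\mathbb F_2$ of degree at most two in the bits of $m$. Fix a formula with binary gates that computes $p$ by adding its monomials. Each input bit occurs at most $2k$ times in this formula. Fix such formulas also for the output bits of every $h\in\mathcal H$. These are linear, so each input bit occurs at most once.

The *features* are the following maps on $\Omega$:

- the bits $m_i$, the words $c_u$ and the hashes $h$;
- the signs $X_{h,a}$, $Y_{h,b}$ and $v_e$;
- the values of all gates in the chosen formulas.

There are $k^{O(1)}$ features, and each takes $k^{O(1)}$ values. Let $U_d\subseteq\mathbb R^\Omega$ be the span of all real functions that depend on at most $d$ features. Then $U_dU_{d'}\subseteq U_{d+d'}$ and
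$$\dim U_6=k^{O(1)}.$$

For a function $f$ on $\Omega$, write $f\succeq_d0$ if $f$ is a sum of squares of elements of $U_d$. For a function $F(m,m')$ on $\Omega^2$, write $F\succeq_d0$ if it is a sum of squares of elements of $U_d\otimes U_d$. The notation $F\preceq_dG$ means $G-F\succeq_d0$.

A linear functional $L:\mathbb R^\Omega\to\mathbb R$ is *$d$-positive* if $L(f^2)\ge0$ for all $f\in U_d$. We use the following rules freely.

1. The relation $\succeq_d0$ is preserved by nonnegative combinations and by increasing $d$. If $F\succeq_d0$ and $G\succeq_{d'}0$, then $FG\succeq_{d+d'}0$.
2. A nonnegative function that depends only on $d$ features, evaluated at one or both arguments, is $\succeq_d0$. Indeed, its square root depends on the same features.
3. If $F\succeq_d0$, then $F(\cdot,z)\succeq_d0$ for every $z\in\Omega$.
4. If $L$ is $d$-positive and $F\succeq_d0$, then $(L\otimes L)(F)\ge0$. This holds because a Kronecker product of psd matrices is psd.

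For a feature $\phi$, let $\sigma_\phi(m,m')=1[\phi(m)\ne\phi(m')]$. Define the collision probability and a scaled Hamming distance by
$$\kappa=\frac1{|\mathcal H|}\sum_{h\in\mathcal H}(1-\sigma_h),\qquad \Delta=2k\sum_{i=1}^{2k}\sigma_{m_i}.$$
Each of $\sigma_\phi$, $1-\sigma_\phi$, $\kappa$, $1-\kappa$ and $\Delta$ is $\succeq_10$.

### The certificates

**Lemma 3.** Let $\phi$ be a hash $h$ or a coordinate $v_e$. Then
$$\sigma_\phi\preceq_2\Delta, \tag{4}$$
$$\Delta\kappa\preceq_3\beta, \tag{5}$$
$$\sigma_\phi\kappa\preceq_3\beta,\qquad \sigma_\phi\kappa\preceq_4\beta\sigma_\phi, \tag{6}$$
$$\langle v(m),v(m')\rangle\preceq_2\kappa+\beta. \tag{7}$$

*Proof of (4).* If a gate $g$ has inputs $g_1,g_2$, then $\sigma_g\preceq_2\sigma_{g_1}+\sigma_{g_2}$ by rule 2. Summing over a formula bounds $\sigma$ of its output by the sum of $\sigma_{m_i}$ over its leaves. This proves (4) for $v_e$. For a hash, first bound $\sigma_h$ by the sum of $\sigma$ over its $t\le2k$ output bits, and then apply the same argument to each bit.

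*Proof of (5).* Let $\sigma$ be the vector $(\sigma_{c_u})_u$, indexed by the vertices of the graph. Put $\mu=\langle\mathbf 1,\sigma\rangle=\|\sigma\|^2$.

Let $\delta_{uw}$ indicate that the encodings of $m$ and $m'$ differ on the edge $uw$. Rule 2 and the distance of $C_0$ give
$$\sigma_{c_u}\sigma_{c_w}\succeq_2\delta_{uw},\qquad \frac1D\sum_{w\sim u}\delta_{uw}\succeq_1 0.03\,\sigma_{c_u}.$$
Averaging gives $\langle\sigma,W\sigma\rangle\succeq_2 0.03\mu$.

By the spectral assumption, the quadratic form $\langle\mathbf 1,x\rangle^2+0.01\|x\|^2$ dominates both $\langle x,Wx\rangle$ and $\|Wx\|^2$. In each case the difference is a sum of squares of linear forms. Substituting $x=\sigma$ yields
$$\mu^2\succeq_2 0.02\,\mu. \tag{8}$$

Using coordinatewise products, define
$$f_0=\mathbf 1-\sigma,\qquad f_{j+1}=(\mathbf 1-\sigma)\,Wf_j.$$
Then $f_j(u)$ is the probability that $m$ and $m'$ have the same words at all vertices of a random $j$-step walk from $u$. For $j\le\ell$, the words along any one such walk are determined by a single hash. Hence
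$$f_j(u)\in U_1\otimes U_1\qquad(0\le j\le\ell).$$
This is why the degree does not grow in the following iteration. For $j<\ell$,
$$\|f_{j+1}\|^2\ \preceq_2\ \|Wf_j\|^2\ \preceq_1\ \langle\mathbf 1,f_j\rangle^2+0.01\|f_j\|^2\ \preceq_2\ (1.01-\mu)\|f_j\|^2.$$
The first difference equals $\|\sigma\,Wf_j\|^2$. The last step is Lagrange's identity for the vectors $\mathbf 1-\sigma$ and $f_j$, since $\langle\mathbf 1,f_j\rangle=\langle\mathbf 1-\sigma,f_j\rangle$ and $\|\mathbf 1-\sigma\|^2=1-\mu$.

Multiply by $\mu\succeq_10$, and use (8) multiplied by $\|f_j\|^2\succeq_10$. This gives
$$\mu\|f_{j+1}\|^2\preceq_3 0.99\,\mu\|f_j\|^2.$$
Also $\mu\|f_0\|^2=\mu(1-\mu)\preceq_11$. A hash uses two independent walks, so $\kappa=\langle\mathbf 1,f_\ell\rangle^2\preceq_1\|f_\ell\|^2$. Therefore
$$\mu\kappa\preceq_3(0.99)^\ell.$$

Each bit $m_i$ occurs in some $c_u$, so $\sigma_{m_i}\preceq_1\sigma_{c_u}\preceq_1n\mu$. Thus $\Delta\preceq_14k^2n\mu$, and (5) follows from (1).

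*Proof of (6).* Multiply (4) by $\kappa$ and apply (5) to get the first inequality. Multiply that inequality by $\sigma_\phi=\sigma_\phi^2$ to get the second.

*Proof of (7).* Fix $h$, and put
$$x_a=X_{h,a}(m)X_{h,a}(m'),\qquad y_b=Y_{h,b}(m)Y_{h,b}(m').$$
These functions lie in $U_1\otimes U_1$, and $|x|^2=|y|^2=q$.

For $s\in\mathbb F_q$, let $H_s=((-1)^{\operatorname{Tr}(abs)})_{a,b}$. Its operator norm $\lambda_s$ is $q$ if $s=0$. Otherwise its rows are orthogonal and $\lambda_s=\sqrt q$. The quadratic form $\lambda_s(|x|^2+|y|^2)/2-x^TH_sy$ is psd, so
$$q^{-2}x^TH_sy\preceq_1\lambda_s/q.$$
Multiply by $1[h(m)+h(m')=s]\succeq_10$ and sum over $s$. We obtain
$$q^{-2}\sum_{a,b}v_{h,a,b}(m)v_{h,a,b}(m')\preceq_2(1-\sigma_h)+q^{-1/2}.$$
Now average over $h$ and use $q^{-1/2}\le\beta$. ∎

These inequalities hold in particular pointwise. For $m\ne m'$ we have $\Delta\ge1$, so
$$\kappa(m,m')\le\beta,\qquad \langle v(m),v(m')\rangle\le2\beta. \tag{9}$$

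## 4. The semidefinite lift

Write $L(v)=(L(v_e))_e$. We will show that $L(v)\in P$ whenever $L$ is 6-positive and $L(1)=1$.

A *cell* is a subset of $\Omega$ defined by one or two equations of the form $h(m)=s$ with $h\in\mathcal H$. The indicator $1_B$ of a cell lies in $U_2$.

### Approximate rounding

**Lemma 4.** Let $L$ be 6-positive, and let $B$ be a cell with $L(1_B)>0$. Put $L_B(f)=L(1_Bf)/L(1_B)$. Then there is $y\in\operatorname{conv}(\{0\}\cup v(B))$ with $\|L_B(v)-y\|\le\alpha/4$.

*Proof.* The functional $L_B$ is 4-positive and $L_B(1)=1$. By (5), $(L_B\otimes L_B)(\Delta\kappa)\le\beta$. Hence some $h\in\mathcal H$ satisfies
$$(L_B\otimes L_B)\big(\Delta(1-\sigma_h)\big)\le\beta.$$
For $s\in\mathbb F_q$, put $L_s(f)=L_B(1[h=s]f)$ and $p_s=L_s(1)$. Each $L_s$ is 3-positive, and $L_s(f)$ depends only on the restriction of $f$ to $B$. The $p_s$ are nonnegative and sum to one. The last display says that
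$$\sum_s(L_s\otimes L_s)(\Delta)\le\beta, \tag{10}$$
and every term of this sum is nonnegative. Call $s$ *heavy* if $p_s\ge\alpha^3$, and *light* otherwise.

*Heavy values.* Fix a heavy $s$. Regard the bits as real 0/1 functions, and let $a_i=L_s(m_i)\in[0,p_s]$. Let $z_s\in\Omega$ have $i$-th bit 1 exactly when $a_i>p_s/2$. Then
$$p_sL_s(\Delta(\cdot,z_s))=2k\sum_ip_s\min(a_i,p_s-a_i)\le2k\sum_i2a_i(p_s-a_i)=(L_s\otimes L_s)(\Delta).$$
By (10),
$$\sum_{s\text{ heavy}}L_s(\Delta(\cdot,z_s))\le\beta/\alpha^3=\alpha^5. \tag{11}$$

We claim that $z_s\in B$. Otherwise one of the hashes $h'$ defining $B$ has $\sigma_{h'}(\cdot,z_s)=1$ throughout $B$. Then (4) and (11) give $p_s=L_s(\sigma_{h'}(\cdot,z_s))\le\alpha^5$, contradicting heaviness.

For every $z\in\Omega$ we have the identity
$$v_e=v_e(z)\big(1-2\sigma_{v_e}(\cdot,z)\big). \tag{12}$$
With (4), it gives $|L_s(v_e)-p_sv_e(z_s)|\le2L_s(\Delta(\cdot,z_s))$. Put
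$$y=\sum_{s\text{ heavy}}p_sv(z_s)\in\operatorname{conv}(\{0\}\cup v(B)).$$
By (11), $\sum_{s\text{ heavy}}L_s(v)$ differs from $y$ by at most $2\alpha^5$ in each coordinate.

*Light values.* The functional $L'=\sum_{s\text{ light}}L_s$ is 3-positive and has $0\le L'(1)\le1$. By (6),
$$\kappa=(1-\sigma_h)\kappa+\sigma_h\kappa\preceq_3(1-\sigma_h)+\beta.$$
Combining this with (7) gives
$$\|L'(v)\|^2=(L'\otimes L')\big(\langle v(m),v(m')\rangle\big)\le\sum_{s\text{ light}}p_s^2+2\beta\le\alpha^3+2\beta.$$

Altogether, $\|L_B(v)-y\|\le2\alpha^5+\sqrt{\alpha^3+2\beta}\le\alpha/4$. ∎

### Exactness

**Proposition 5.** If $L$ is 6-positive and $L(1)=1$, then $L(v)\in P$.

*Proof.* Let $\langle\xi,y\rangle\le\theta$ be any inequality valid on $P$, and put
$$g(m)=\theta-\langle\xi,v(m)\rangle\ge0.$$
We must prove that $L(g)\ge0$.

**Step 1: the Hamming balls provide a margin.** Let $I$ consist of $\alpha N$ coordinates with the largest values of $|\xi_e|$. Consider the vector that has the signs of $\xi$ on $I$, with zeros counted as positive, and vanishes elsewhere. It is the midpoint of a point of $A$ and a point of $-A$: fill the other coordinates with all $+1$, or with all $-1$. Hence
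$$\theta\ge\frac1N\sum_{e\in I}|\xi_e|.$$

If $\min_{e\in I}|\xi_e|=0$, then $\xi$ is supported on $I$. In that case $g$ is a nonnegative combination of $1$ and the functions $1\pm v_e$, so $L(g)\ge0$.

Otherwise rescale so that this minimum is 1. Write $\xi=\eta+\zeta$, where $\eta$ is obtained by clipping each coordinate of $\xi$ to $[-1,1]$. Then $\|\eta\|\le1$ and $\theta\ge\alpha+N^{-1}\sum_e|\zeta_e|$. Therefore
$$g=g_0+\alpha-\langle\eta,v\rangle,\qquad g_0=c_0+\frac1N\sum_e(|\zeta_e|-\zeta_ev_e), \tag{13}$$
for a constant $c_0\ge0$. In particular, $g_0\succeq_10$.

**Step 2: there are few exceptional codewords.** Let
$$Z=\{z\in\Omega:\ \langle\eta,v(z)\rangle>\alpha/4\}.$$
By Cauchy–Schwarz and (9),
$$(|Z|\alpha/4)^2\le\Big\|\sum_{z\in Z}v(z)\Big\|^2\le|Z|+2\beta|Z|^2.$$
Thus $|Z|\le32/\alpha^2$, and so $|Z|^2\beta<1$. By (9) and a union bound, some $h_0\in\mathcal H$ is injective on $Z$.

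Every cell $B$ disjoint from $Z$ satisfies
$$L(1_Bg)\ge\frac\alpha2L(1_B). \tag{14}$$
If $L(1_B)=0$, both sides vanish, since $L(1_Bg)^2\le L(1_B)L(g^2)$. Otherwise Lemma 4 gives $\langle\eta,L_B(v)\rangle\le\alpha/4+\alpha/4$, and (14) follows from (13).

It suffices to prove $L(1_{B_0}g)\ge0$ for each fibre $B_0$ of $h_0$. By (14), we may assume that $B_0\cap Z=\{z\}$.

**Step 3: a fibre with one exceptional codeword.** The functional $L_0(f)=L(1_{B_0}f)$ is 5-positive. Write
$$\kappa_z=\kappa(\cdot,z),\qquad \sigma_e=\sigma_{v_e}(\cdot,z),\qquad \rho=L_0(1-\kappa_z)\ge0.$$

For $h\in\mathcal H$ and $s\ne h(z)$, the cell $B_0\cap\{h=s\}$ is disjoint from $Z$. Sum (14) over these $s$ and average over $h$. This gives
$$L_0((1-\kappa_z)g)\ge\alpha\rho/2. \tag{15}$$

We next show that the possible loss in $L_0(\kappa_zg)$ is also proportional to $\rho$. Put $\varepsilon_e=L_0(\kappa_z\sigma_e)$, so that $0\le\varepsilon_e\le L_0(\kappa_z)$. The second inequality in (6), together with $\sigma_e(1-\kappa_z)\preceq_21-\kappa_z$, gives
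$$\varepsilon_e\le\beta L_0(\sigma_e)\le\beta(\varepsilon_e+\rho).$$
Hence $\varepsilon=\max_e\varepsilon_e$ satisfies
$$\varepsilon\le L_0(\kappa_z),\qquad \varepsilon\le2\beta\rho. \tag{16}$$

By (12),
$$g=g(z)+\sum_e\frac{2\xi_ev_e(z)}N\,\sigma_e.$$
The absolute values of the negative coefficients in this sum add up to at most
$$\frac1N\sum_e\big(|\zeta_e|-\zeta_ev_e(z)\big)+\frac2N\sum_e|\eta_e|\ \le\ g_0(z)+2\ \le\ g(z)+3.$$
Using $g(z)\ge0$ and (16), we obtain
$$L_0(\kappa_zg)\ge g(z)L_0(\kappa_z)-(g(z)+3)\varepsilon\ge-3\varepsilon\ge-6\beta\rho.$$
Adding (15) gives $L_0(g)\ge(\alpha/2-6\beta)\rho\ge0$. ∎

### Proof of Theorem 1(a)

We use the standard disjunctive formulation of the convex hull of a union. We claim that $P$ is the set of points $L(v)+y^+-y^-$ for which there are scalars $\lambda_+,\lambda_-$ with
$$\begin{gathered}L\text{ is 6-positive},\qquad L(1)+\lambda_++\lambda_-=1,\\ -\lambda_\pm\le y_e^\pm\le\lambda_\pm\ \text{ for all }e,\qquad \langle\mathbf 1,y^\pm\rangle\ge(1-2\alpha)\lambda_\pm.\end{gathered}\tag{17}$$

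This set is convex and contains $A$ and $-A$. It contains $v(\Omega)$ because point evaluations are 6-positive. Conversely, it lies in $P$ by Proposition 5 and (3). Here $L(1)=0$ forces $L(v)=0$, since $1\pm v_e\succeq_10$.

Choose a basis $(u_i)$ of $U_6$. As $L$ varies, the matrices $(L(u_iu_j))_{i,j}$ form a linear space. The functional $L$ is 6-positive exactly when its matrix is psd, and $L(1)$ and $L(v)$ are linear functions of this matrix. Thus (17) is a semidefinite lift of size at most
$$\dim U_6+4N+2=k^{O(1)}.$$

It remains to check constructibility. All objects in Section 2 are computable in polynomial time. Every feature is a linear map or, up to sign encoding, a polynomial of degree at most two over $\mathbb F_2$. Hence $U_6$ and $U_{12}$ are spanned by explicit lists of $k^{O(1)}$ functions $(-1)^p$ with $\deg p\le2$.

The linear relations among these functions form the kernel of their Gram matrix under the uniform measure. Each entry of that matrix is a quadratic exponential sum over $\mathbb F_2$, which is computable in polynomial time by reducing the quadratic form to normal form. This gives the linear equations of the lift. ∎

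## 5. The lower bound

Let $m\in\Omega$ and $\xi\in\{-1,1\}^N$ be independent and uniform. Subscripted norms of functions of $m$ and $\xi$ refer to this probability measure. Put $p=r/(r-1)$.

We use Bonami's inequality [O'D, Theorem 9.21]: a polynomial $f$ of degree at most $d$ in independent uniform signs satisfies
$$\|f\|_r\le(r-1)^{d/2}\|f\|_2\qquad(r\ge2).$$

**Lemma 6.** For every $u\in\mathbb R^N$,
$$\|u\cdot\xi\|_r\le\sqrt r\,|u|,\qquad \|u\cdot v(m)\|_r\le r|u|.$$

*Proof.* The first bound is Bonami's inequality with $d=1$.

For the second, define $\tilde v$ by replacing all $X_{h,a}$ and $Y_{h,b}$ in (2) by independent uniform signs, independent also of $m$. For fixed $m$, the coordinates of $\tilde v$ are, up to sign, distinct monomials of degree two. Since $r$ is even, Bonami's inequality gives
$$\mathbb E(u\cdot\tilde v)^r\le(r-1)^r|u|^r.$$

Compare a product of $r$ coordinates of $v$ with the corresponding product for $\tilde v$. If every $X$ and $Y$ factor occurs an even number of times, the two expectations agree.

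Otherwise the product for $\tilde v$ has mean zero, and the product for $v$ has the form
$$(-1)^{\operatorname{Tr}(\gamma m^{(1)}m^{(2)})+\lambda(m)}$$
with $\lambda$ linear. Here $\gamma\ne0$, because it is a nonempty sum of at most $2r$ distinct members of our independent family. Averaging over $m^{(2)}$ gives zero for all but one value of $m^{(1)}$, so the mean is $\pm2^{-k}$.

Expanding the $r$-th power, and using $\sum_e|u_e|\le\sqrt N|u|$ and $N^{r/2}\le2^k$, we get
$$\mathbb E(u\cdot v)^r\le\big((r-1)^r+2^{-k}N^{r/2}\big)|u|^r\le r^r|u|^r.\qquad∎$$

For a matrix $F(m,\xi)$, define the linear functional
$$\Phi(F)=-\mathbb E\big[F(m,\xi)\,(\xi\cdot v(m))\big].$$

**Lemma 7.** $|\Phi(F)|\le r^{3/2}\operatorname{rank}(F)\,\|F\|_p$.

*Proof.* For functions $a(m)$ and $b(\xi)$, Hölder's inequality and Lemma 6 give
$$|\mathbb E[a\,v]|=\max_{|u|=1}\mathbb E[a\,(u\cdot v)]\le r\|a\|_p,\qquad |\mathbb E[b\,\xi]|\le\sqrt r\,\|b\|_p.$$
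By independence, $|\Phi(ab)|\le r^{3/2}\|a\|_p\|b\|_p$.

Auerbach's lemma says that every finite-dimensional normed space has a basis of unit vectors whose coordinate functionals have norm one. Take such a basis $(a_i)$ for the column space of $F$ in $L_p(\Omega)$. Then $F=\sum_ia_i(m)b_i(\xi)$ with $|b_i(\xi)|\le\|F(\cdot,\xi)\|_p$. Hence $\|b_i\|_p\le\|F\|_p$, and we sum over $i$. ∎

### A matrix of slacks

Let $G$ be the set of sign vectors $\xi$ such that $\xi\cdot y\le3\alpha N$ for all $y\in P$. For $\xi\in G$ it suffices that $\xi\cdot y\le\alpha N$ at the $4^k$ codewords and at $\pm\mathbf 1$. Since $N\ge q^2\ge\alpha^{-32}$, Hoeffding's inequality gives
$$\Pr[\xi\notin G]\le(4^k+2)e^{-\alpha^2N/2}\le e^{-k}.$$

Define the nonnegative matrix
$$M(m,\xi)=1_G(\xi)\,\big(3k\alpha N-\xi\cdot v(m)\big).$$
For every $m$, the variable $\xi\cdot v(m)$ has mean zero and variance $N$. Consequently
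$$\Phi(M)\ge N-2N^2e^{-k}\ge N/2,\qquad \|M\|_p\le\|M\|_2\le3k\alpha N+\sqrt N\le4k\alpha N. \tag{18}$$

### Proof of Theorem 1(b) and (c)

Suppose that $P\subseteq Q\subseteq kP$ and $Q=\pi\big((K_1\times\dots\times K_R)\cap\mathcal A\big)$, with $\dim K_j\le k^2$. We first apply the factorization argument of [Yan, GPT].

Replace the product cone by its smallest face containing the feasible set. This face is a product of faces, and $\mathcal A$ meets its relative interior. For $\xi\in G$, the inequality $\xi\cdot y\le3k\alpha N$ is valid on $Q$. Conic duality therefore gives, for all feasible $x=(x_1,\dots,x_R)$,
$$3k\alpha N-\xi\cdot\pi(x)=c_\xi+\sum_{j=1}^R\lambda_{\xi,j}(x_j),$$
where $c_\xi\ge0$ and each $\lambda_{\xi,j}$ is linear and nonnegative on the $j$-th face. Choose a feasible preimage of each codeword. We obtain
$$M=F_0+F_1+\dots+F_R,\qquad F_j\ge0,\qquad \operatorname{rank}F_j\le k^2.$$

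Nonnegativity implies $\sum_jF_j^p\le M^p$ entrywise. By Hölder's inequality,
$$\sum_j\|F_j\|_p\le(R+1)^{1/r}\|M\|_p.$$
Lemma 7 and (18) now give
$$N/2\le k^2r^{3/2}(R+1)^{1/r}\cdot4k\alpha N.$$
Since $r\le k$, $\alpha\le k^{-5}$ and $r=\Theta(k/\log k)$, we conclude that
$$R+1\ge\big(\sqrt k/8\big)^r=2^{\Omega(k)}.$$

This proves (c). Taking $K_j=\mathbb R_+$ gives the lower bound in (b). For the upper bound, replace $L$ in (17) by a nonnegative measure on $\Omega$. This gives $\operatorname{xc}(P)\le4^k+4N+2$. ∎

### Proof of Corollary 2

The bound on psd rank is Theorem 1(a).

The slack of any valid inequality is a nonnegative combination of facet slacks. So $M$ arises from $S$ by selecting rows and taking nonnegative combinations of columns. Applying these operations to an optimal decomposition for $\tau=\tau_+(S)$ gives
$$M=\sum_j\lambda_jF_j,\qquad \sum_j\lambda_j=\tau,\qquad 0\le F_j\le M,\qquad \operatorname{rank}F_j\le1.$$
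Then $\sum_j\lambda_jF_j^p\le M^{p-1}\sum_j\lambda_jF_j=M^p$. Hölder's inequality gives $\sum_j\lambda_j\|F_j\|_p\le\tau^{1/r}\|M\|_p$. By Lemma 7 and (18),
$$N/2\le r^{3/2}\tau^{1/r}\cdot4k\alpha N,$$
and hence $\tau\ge2^{\Omega(k)}$. ∎

## 6. Remaining questions

We do not know whether $\operatorname{xc}(P)$ can be as large as $2^{\Omega(\operatorname{sxc}(P))}$. Our polytopes are also built for the purpose. In particular, Theorem 1 does not decide Yannakakis's question of whether stable set polytopes of perfect graphs have polynomial-size linear lifts.
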